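\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
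\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The Boltzmann hypothesis and the Euler equations\\
for a Fermi gas with internal levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent{\bf Abstract.}
We construct a continuum Fermi gas, in any dimension, whose Hamiltonian is time independent, translation invariant and of short range, and which satisfies the Boltzmann hypothesis: every translation invariant stationary state of finite energy density is a mixture of equilibrium states and ground states. We deduce that its Schr\"odinger dynamics, at fixed coupling and positive temperature, converges in the hydrodynamic limit to the compressible Euler equations, as long as the solution is regular and stays in a one-phase region. Such regions are shown to exist at weak coupling. No noise is added, and no ergodicity or cutoff assumption is made. The particles have bounded velocities and infinitely many internal levels, and the interaction contains an arbitrarily weak many-body term.
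\end{small}

\section{Introduction}

This paper concerns the derivation of the compressible Euler equations
\begin{equation}
\partial_tn+\Div(nu)=0,\qquad
\partial_tg+\Div(g\otimes u)+\nabla p=0,\qquad
\partial_te+\Div((e+p)u)=0
\label{euler}
\end{equation}
from many-body Schr\"odinger dynamics. Here $n$, $g$ and $e$ are the densities of particles, momentum and energy. The velocity $u$ and the pressure $p$ are the functions of $(n,g,e)$ given by equilibrium statistical mechanics. We work in the hydrodynamic scaling: space and time are dilated by the same factor $L$, while the interaction, the density, the temperature and Planck's constant stay fixed. Nachtergaele and Yau~\cite{NY} reduced this problem to two cutoff assumptions and to the \emph{Boltzmann hypothesis}, which says that the ergodic stationary states of the infinite gas are Gibbs states. To our knowledge, this hypothesis has not been verified for any quantum gas.

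We construct a gas for which it holds, and we derive~\eqref{euler} for this gas with no assumption on its dynamics. The mechanism is the following. From a state which does not maximize the entropy, local operations can extract work in proportion to the volume. We add to the Hamiltonian a weak term which performs such operations and uses the work to lift a particle into a long chain of internal levels. Stationarity then forces the whole chain to be occupied, which is impossible at finite density. Once the stationary states are known, the Euler equations follow from the conservation of entropy and the Gibbs variational principle. No large deviation estimate is needed.

The Hamiltonian is designed for this purpose. It may contain any smooth local interaction among finitely many internal levels, and the added term may be arbitrarily weak. However, the added term involves arbitrarily many particles, and the kinetic energy has bounded gradient, as in the classical work~\cite{OVY}. For structureless particles with quadratic kinetic energy and a pair potential, the problem remains open.

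Sections~\ref{sec-cl} and~\ref{sec-qu} recall what is known about the Euler limit. The model is described in Section~\ref{sec-setup}. The Boltzmann hypothesis and the Euler limit are Theorems~\ref{thm-B} and~\ref{thm-E} in Section~\ref{sec-main}. Section~\ref{sec-weak} shows that one-phase regions exist at weak coupling. The more technical propositions are proved in Section~\ref{sec-proofs}, and Appendix~\ref{app} lists the notation.

\section{The Euler limit in classical mechanics}
\label{sec-cl}

{\bf Hamiltonian dynamics with weak noise.} The idea that~\eqref{euler} follows from local equilibrium is due to Morrey~\cite{Mo}. Using the relative entropy method of~\cite{Y}, Olla, Varadhan and Yau~\cite{OVY} proved it for particles with bounded velocities, after adding a weak conservative noise. The noise serves to classify the stationary states. See~\cite{PS} for a recent discussion of the deterministic problem.

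\medskip\noindent{\bf The kinetic route.} Deng, Hani and Ma~\cite{DHM} derived the Euler equations of the ideal gas from hard sphere dynamics through the Boltzmann equation. In that limit the volume fraction tends to zero.

\medskip\noindent{\bf Weak--strong uniqueness.} A measure-valued solution of a system of conservation laws whose total entropy does not decrease coincides with the classical solution having the same data~\cite{Da,DP,BDS}. We shall use this argument, with states of the infinite gas in place of Young measures.

\section{The Euler limit in quantum mechanics}
\label{sec-qu}

{\bf The conditional theorem.} Consider fermions in three dimensions with kinetic energy $k^2/2$ and a superstable pair potential of finite range. The central assumption of~\cite{NY} is:
\begin{quote}
{\bf Assumption (B)} A translation invariant, ergodic, stationary state is a Gibbs state, provided its density and energy lie in the one-phase region and its specific entropy relative to some Gibbs state is finite.
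\end{quote}
\begin{thm}[\cite{NY}]
Suppose that {\bf (B)} holds, and that a Gaussian bound on momenta and a moment bound on local particle numbers hold in the Gibbs states and along the evolution. Given a smooth solution of~\eqref{euler} in the one-phase region, the evolved local Gibbs state has relative entropy $o(L^3)$ with respect to the local Gibbs state of that solution.
\end{thm}
We do not use this theorem, since our Hamiltonian is not of this form.

\medskip\noindent{\bf Unconditional results.} Euler scale limits are known for quasi-free systems~\cite{MS} and for the disordered harmonic chain~\cite{HH}, where the microscopic equations are linear. Euler equations have also been obtained for bosons in combined mean-field and semiclassical limits~\cite{CSWZ,Ro}, which do not involve local thermal equilibrium.

\medskip\noindent{\bf Passivity and entropy balance.} Two further ideas enter our proofs. The first is the characterization of equilibrium by the impossibility of extracting work, due to Pusz and Woronowicz~\cite{PW}. The second is to write a specific relative entropy as a free energy excess whose entropy term is conserved, so that convergence of the state follows from that of a few forces or currents. For spatially homogeneous, slowly driven spin systems this is done in~\cite[Section~4.2]{JPT}.

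\section{Hydrodynamic theory}

\subsection{Setup}
\label{sec-setup}

{\bf The gas.} Fix $d\ge1$ and a smooth function $\varepsilon:\rr^d\to[1,\infty)$ whose derivatives of all orders $\ge1$ are bounded, with $\varepsilon(k)/|k|\to c\in(0,\infty)$ as $|k|\to\infty$. An example is $\sqrt{1+k^2}$. The internal space of a particle has an orthonormal basis
\[
|m,j\rangle,\qquad m\ge3,\qquad 1\le j\le M_m=\lceil\exp(m^{9/10})\rceil .
\]
The one-particle Hamiltonian is $h=\varepsilon(k)+h_{\rm int}$, where $k=-\ii\nabla$,
\[
h_{\rm int}|m,j\rangle=m|m,j\rangle+|m,j-1\rangle+|m,j+1\rangle ,
\]
and $|m,0\rangle=|m,M_m+1\rangle=0$. Thus each $m$ labels a chain of $M_m$ levels with energies in $[m-2,m+2]$. Note that $\tr\e^{-\beta h_{\rm int}}<\infty$ for all $\beta>0$.

Let $\fA$ be the CAR algebra over the one-particle space and $\tau_x$, $x\in\rr^d$, the translations. We write $\cN$ for the number operator and $P=\dG(k)$ for the momentum. Gauge invariant elements are called \emph{neutral}. A \emph{test function} is a finite sum of vectors $f\otimes|m,j\rangle$ with $f\in C_c^\infty(\rr^d)$. We denote by $\fD$ the $\ast$-algebra generated by the $a(f)$ with $f$ a test function.

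\begin{defn}
An \emph{interaction} is a sum $w=\sum_{r\ge0}w_r$ of neutral self-adjoint elements of $\fD$ which annihilate the Fock vacuum, for which there are numbers $R_r\ge1$ and $C_\alpha$ with the following properties.
\begin{enumerate}[(1)]
\item $w_r$ lies in the algebra generated by an orthonormal family $\cF_r$ of at most $R_r$ test functions. These are supported in $\{|x|,m,j\le R_r\}$ and satisfy $\|\partial^\alpha f\|\le C_\alpha R_r^{|\alpha|}$.
\item $\sum_rR_r^p\|w_r\|<\infty$ for all $p$.
\end{enumerate}
\end{defn}

On the torus $\rr^d/L\zz^d$, with $L$ a large integer, the Hamiltonian is
\[
H_L=H_L^0+\int\tau_x(w^L)\,\dd x,\qquad H_L^0=\dG(h),\qquad w^L=\sum_{R_r<L/10}w_r .
\]
It is a bounded perturbation of $H_L^0$ and commutes with $\cN$ and $P$. In infinite volume we only need the derivation $\fD\to\fA$ given by
\[
[H,X]=[\dG(h),X]+\int_{\rr^d}[\tau_x(w),X]\,\dd x .
\]
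A state $\omega$ is \emph{stationary} if $\omega([H,X])=0$ for all $X\in\fD$.

\medskip\noindent{\bf States and fields.} The two-point function of a translation and gauge invariant state $\omega$ is a matrix valued Fourier multiplier $\gamma_\omega(k)$. Let $\cS$ be the set of such states for which
\[
e_0(\omega)=(2\pi)^{-d}\int\tr(h(k)\gamma_\omega(k))\,\dd k<\infty .
\]
A \emph{symbol} is a function $F(k)=F'(k)+F''(k)h_{\rm int}$, where $F',F''$ are real and smooth, with $|\partial^\alpha F'|\le C_\alpha\jb k$ and $|\partial^\alpha F''|\le C_\alpha$. Here $\jb k=1+|k|$. A \emph{field} is a pair $O=(F,v)$ of a symbol and a neutral self-adjoint $v\in\fA$. Its density in $\omega\in\cS$ is
\[
O(\omega)=(2\pi)^{-d}\int\tr(F\gamma_\omega)\,\dd k+\omega(v).
\]
Let $\TT^d=\rr^d/\zz^d$. For real $\varphi\in C^{d+4}(\TT^d)$ we set $\varphi_L(x)=\varphi(x/L)$ and
\[
O_L(\varphi)=\dG\bigl(\tfrac12\{\varphi_L,F\}\bigr)+\int\varphi_L(x)\tau_x(v^L)\,\dd x ,
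\]
where $v^L\in\fD$ is supported in $|x|<L/10$ and tends to $v$. The choice of $v^L$ only affects $O_L(\varphi)$ by $o(L^d)$ in norm.

The conserved fields are $Q_0=(1,0)$, $Q_a=(k_a,0)$ for $1\le a\le d$, and $Q_{d+1}=(h,w)$, with $w^L$ as above. Their symbols are denoted $F_a$ and their densities $q(\omega)=(n,g,e)(\omega)$. Any field satisfies $|O(\omega)|\le C(1+|q(\omega)|)$.

\begin{prop}\label{prop-cons}
There are fields $J_{aj}$, with zero density in the vacuum, such that for every $\varphi\in C^{d+4}(\TT^d)$, in the sense of forms,
\[
\pm\Bigl(\ii L[H_L,Q_{a,L}(\varphi)]-\sum_{j=1}^dJ_{aj,L}(\partial_j\varphi)\Bigr)\le o(1)\,(H_L^0+L^d).
\]
\end{prop}

\noindent{\bf Entropy.} There is a real $\theta\in C_c^\infty(\rr)$ such that the functions
\[
\sqrt2\,\theta(x-z)\cos\bigl(\pi(b+\tfrac12)(x-z)\bigr),\qquad z\in\zz,\quad b=0,1,\dots,
\]
form an orthonormal basis of $L^2(\rr)$~\cite{CM}. Tensor products give an orthonormal basis of test functions $\phi_i$, where $i=(z,\iota)$, $z\in\zz^d$, and $\iota=(b,m,j)$. Its periodization is an orthonormal basis on the torus. We write $a_i=a(\phi_i)$, and $\fA_\Xi$ for the algebra generated by a set $\Xi$ of modes.

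The Fourier transform of $\phi_i$ is, up to phases, a sum of $2^d$ translates of a fixed Schwartz function. Hence $\sum_b\jb b|\hat\phi_{0,b}(k)|^2\le C\jb k$, and integration by parts gives, for all $p$,
\begin{equation}
|\langle\phi_i,G(k)\phi_{i'}\rangle|\le C_p\jb b^{\sigma}\jb{i-i'}^{-p}
\qquad\text{if }|\partial^\alpha G|\le C_\alpha\jb k^\sigma\text{ for all }\alpha .
\label{matrix}
\end{equation}
Here $C_p$ is linear in finitely many $C_\alpha$. The same bound holds on the torus. The expansion of a test function converges in all Sobolev norms, with supports in a fixed compact set. Therefore the polynomials in the $a_i,a_i^*$ with coefficients in $\mathbb Q+\ii\mathbb Q$ form a countable set $\fD_0$ which is dense in $\fD$ for the graph norm of $([H,\cdot\,],[P,\cdot\,])$.

Set $E_\iota=\jb b+m$. Then $\sum_\iota\e^{-\eta E_\iota}<\infty$ for all $\eta>0$, and
\begin{equation}
\sum_\iota E_\iota\,\omega(a_{0\iota}^*a_{0\iota})\le Ce_0(\omega).
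\label{weights}
\end{equation}
For a finite set $B$ of labels $\iota$, the modes $\zz^d\times B$ form a lattice fermion system. Its specific entropy
$s_B(\omega)=\lim_{\Lambda\uparrow\zz^d}S(\omega|_{\Lambda\times B})/|\Lambda|$
is affine and upper semicontinuous~\cite{AM}. A mode with occupation $x$ has entropy at most $\eta E_\iota x+\e^{-\eta E_\iota}$. By subadditivity and the triangle inequality, for $B\subset B'$ and $\eta>0$,
\begin{equation}
|s_{B'}(\omega)-s_B(\omega)|\le C\eta\,e_0(\omega)+\sum_{\iota\notin B}\e^{-\eta E_\iota}.
\label{tail}
\end{equation}
Thus $s(\omega)=\lim_Bs_B(\omega)$ exists. It is affine, upper semicontinuous on the sets $\{e_0\le C\}$, and satisfies $0\le s\le\eta e_0+C_\eta$.

The neutral subalgebra is asymptotically abelian for translations, so every $\omega\in\cS$ has a unique ergodic decomposition $\omega=\int\nu\,\dd\pi_\omega(\nu)$; see~\cite[Section~4.3]{BR}. The measure $\pi_\omega$ is carried by $\cS$, and $s(\omega)$ and $O(\omega)$ are the averages of $s(\nu)$ and $O(\nu)$.

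All density matrices below are assumed to commute with $\cN$.

\begin{prop}\label{prop-loc}
Let $\rho_L(t)$, $0\le t\le t_*$, be density matrices, continuous in $t$, with $\tr\rho_L(t)H_L^0\le CL^d$ and with entropy $S_L$ independent of $t$. Fix a finite dimensional space of symbols containing $h$. Along a subsequence, there are states $\omega_{t,x}\in\cS$ and measures $D_t^F$ on $\TT^d$, linear in $F$, with the following properties.
\begin{enumerate}[(1)]
\item $\tr\rho_L(t)\tau_{Lx}(X)\to\omega_{t,x}(X)$ weak$^*$ in $L^\infty(\dd t\,\dd x)$, for all $X\in\fD$.
\item $L^{-d}\tr\rho_L(t)O_L(\varphi)\to\int\varphi\,O(\omega_{t,x})\,\dd x+\int\varphi\,\dd D_t^F$ weak$^*$ in $L^\infty(\dd t)$, for $O=(F,v)$.
\item $D_t^F\ge0$ if $F\ge0$ outside a bounded set of $(k,m)$. In particular, $D_t=D_t^h$ is positive and $|D_t^F|\le C_FD_t$.
\item $\int s(\omega_{t,x})\,\dd x\ge\limsup L^{-d}S_L$ for a.e.\ $t$.
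\end{enumerate}
\end{prop}
We call $(\omega_{t,x},D_t)$ a \emph{local limit}. The measure $D_t$ is the energy lost to infinitely high momenta or internal levels.

\medskip\noindent{\bf Equilibrium.} Let $\cC$ be the open convex cone of vectors
\[
\lambda=(\lambda_0,\dots,\lambda_{d+1})=\beta(-\mu,-u,1),\qquad\beta>0,\quad\mu\in\rr,\quad|u|<c .
\]
Uniformly on compact subsets of $\cC$, one has $\sum_a\lambda_aF_a\ge2c_1h-C$ with $c_1>0$. Set
\[
\psi(\lambda)=\sup_{\omega\in\cS}\bigl(s(\omega)-\lambda\cdot q(\omega)\bigr),\qquad
I(\omega,\lambda)=\lambda\cdot q(\omega)+\psi(\lambda)-s(\omega)\ge0 .
\]
The function $\psi$ is finite and convex on $\cC$. The zeros of $I(\cdot,\lambda)$ are the \emph{equilibrium states} at $\lambda$. A \emph{profile} is a map $\lambda\in C^{d+4}(\TT^d,\cC)$. Its local Gibbs state is
\[
\rho_L^\lambda=Z_L(\lambda)^{-1}\e^{-Q_L(\lambda)},\qquad Q_L(\lambda)=\sum_aQ_{a,L}(\lambda_a).
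\]
We write $S(\rho|\rho')=\tr\rho(\log\rho-\log\rho')$.

\begin{prop}\label{prop-var}
Let $\lambda$ be a profile.
\begin{enumerate}[(1)]
\item $L^{-d}\log Z_L(\lambda)\to\int\psi(\lambda(x))\,\dd x$. In particular, $p=\psi/\beta$ is the usual thermodynamic pressure.
\item If $S(\rho_L|\rho_L^\lambda)=o(L^d)$, then $\tr\rho_LH_L^0=O(L^d)$. Every local limit of $\rho_L$ satisfies $D=0$ and $I(\omega_x,\lambda(x))=0$ a.e., and $L^{-d}S(\rho_L)\to\int s(\omega_x)\,\dd x$ along the corresponding subsequence.
\end{enumerate}
\end{prop}

Propositions~\ref{prop-cons}--\ref{prop-var} are proved in Section~\ref{sec-p1}.

\subsection{Main results}
\label{sec-main}

Let $w_0\in\fD$ be neutral and self-adjoint, and annihilate the vacuum. It may be zero, or a smeared pair interaction. We now define the term that will be added to it.

Choose a sequence $(U_r,i_r)_{r\ge1}$ in which every pair $(\e^{\ii A},i)$, with $A\in\fD_0$ neutral and self-adjoint and $i$ a mode, occurs infinitely often. Choose integers $\ell_r$, and set $N_r=\ell_r^d$, so that:
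\begin{itemize}
\item $\ell_1$ is large, and $N_1^{1/2}$ exceeds every $m$ occurring in $w_0$;
\item $N_{r+1}\ge N_r^3$;
\item $U_r$ and $a_{i_r}$ involve at most $\ell_r^{1/3}$ modes, all with $|i|\le\ell_r^{1/3}$.
\end{itemize}
The set
\[
Y_r=\{(l_1^{3/2},\dots,l_d^{3/2}):\ l_j\in\zz,\ \ell_r\le l_j<2\ell_r\}
\]
has $N_r$ points, at mutual distances at least $\ell_r^{1/2}$. So the factors of
\[
\cU_r=\prod_{y\in Y_r}\tau_y(U_r)
\]
have disjoint supports. Fix an even $\chi\in C_c^\infty(\rr^d)$ with $\chi\ge0$ and $\int\chi=1$, and set $\chi_r(x)=N_r^{2d}\chi(N_r^2x)$. Define
\begin{equation}
w_*=\sum_{r\ge1}w_r,\qquad
w_r=\e^{-N_r^{4/5}}\sum_{N_r^{19/20}\le m\le N_r^2}
\Bigl(a^*(\chi_r\otimes|m,1\rangle)\,\cU_r\,a_{i_r}+\text{h.c.}\Bigr).
\label{wstar}
\end{equation}
This is an interaction, with $R_r=N_r^3$ and $\|w_r\|\le CN_r^{d+2}\e^{-N_r^{4/5}}$. The support of $w_r$ has diameter $O(N_r^{3/(2d)})$. Thus for $d\ge2$ the terms decay faster than exponentially in their diameter, and for $d=1$ as a stretched exponential.

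For a neutral unitary $U\in\fD$, set $\Delta_H(U)=U^*[H,U]$ and $\Delta_P(U)=U^*[P,U]$. These are the changes of energy and momentum caused by $U$. We call $\nu\in\cS$ \emph{passive} if, for all such $U$,
\begin{equation}
\nu(\Delta_H(U))+c\,|\nu(\Delta_P(U))|\ge0 .
\label{passive}
\end{equation}

\begin{prop}\label{prop-pass}
Let $w=w_0+\kappa w_*$ with $\kappa\ne0$, and let $\omega\in\cS$ be stationary. Then $\pi_\omega$-almost every $\nu$ is passive or is the vacuum.
\end{prop}

\begin{proof}
We work in the GNS representation of $\fA$ induced by $\omega$, with cyclic vector $\Omega$. Define $\sP$ by $\e^{-\ii x\cdot\sP}X\Omega=\tau_x(X)\Omega$. By stationarity, $\sH X\Omega=[H,X]\Omega$ defines a symmetric operator on $\fD\Omega$. Hence
\[
\sT=\sH+\varepsilon(-\sP)
\]
is symmetric on $\fD\Omega$. We use the same letter for a self-adjoint extension of it to a larger Hilbert space; one exists because $\sT\oplus(-\sT)$ has equal deficiency indices.

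Fix a pair $(U,i)$, and let $r\to\infty$ along the indices with $(U_r,i_r)=(U,i)$. Write $N=N_r$ and $\xi_r=\cU_ra_i\Omega$. We compute the spectral measure of $\sT$ in $\xi_r$ in two ways.

\medskip\noindent\emph{Step 1: the chains.} Fix $m\in[N^{19/20},N^2]$. Write $M=M_m$, and set
\[
\Psi_j=a(\chi_r\otimes|m,j\rangle)\Omega\quad(1\le j\le M),\qquad\Psi_{M+1}=0 .
\]
Since $|\hat\chi_r|\le1$, we have $\sum_j\|\Psi_j\|^2\le n(\omega)$.

Consider the commutator of $H$ with $a(\chi_r\otimes|m,j\rangle)$. Its kinetic part cancels against $\varepsilon(-\sP)$, because $[\dG(\varepsilon),a(f)]\Omega=-\varepsilon(-\sP)a(f)\Omega$. The chain $m$ occurs neither in $\cU_ra_i$ nor in $w_{r'}$ for $r'<r$. So these $w_{r'}$ do not contribute, and $w_r$ contributes only for $j=1$. We obtain
\begin{equation}
(\sT+m)\Psi_j+\Psi_{j-1}+\Psi_{j+1}=\zeta_j\quad(1\le j\le M),\qquad
\Psi_0=\kappa\,\e^{-N^{4/5}}\hat\chi_r(\sP)^2\xi_r .
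\label{ladder}
\end{equation}
Here $\zeta_j$ comes from the terms $r'>r$. Since $N_{r'}\ge N^3$, for large $r$ we have
\[
\|\zeta_j\|\le C\|\chi_r\|\sum_{r'>r}R_{r'}^d\|w_{r'}\|\le\e^{-N^2}.
\]

Let $\sE$ be the spectral projection of $\sT$ on $[-m-1,-m+1]$, and $A=(\sT+m)\sE$. Then $\|A\|\le1$, so the quadratic form
\[
\mathfrak q(\Phi,\Phi')=\|\Phi\|^2+\|\Phi'\|^2+\operatorname{Re}\langle\Phi,A\Phi'\rangle
\]
lies between $\frac12$ and $\frac32$ times $\|\Phi\|^2+\|\Phi'\|^2$. It is invariant under $(\Phi,\Phi')\mapsto(\Phi',-A\Phi'-\Phi)$. Set $\mathfrak q_j=\mathfrak q(\sE\Psi_j,\sE\Psi_{j+1})$. By~\eqref{ladder}, $\mathfrak q_0^{1/2}\le\mathfrak q_j^{1/2}+M\e^{-N^2}$ for $1\le j\le M$. Since $\sum_{j=1}^M\mathfrak q_j\le3n(\omega)$, it follows that
\[
\|\sE\Psi_0\|^2\le12\,n(\omega)M^{-1}+4M^2\e^{-2N^2}.
\]
Now $\exp(N^{0.855})\le M\le2\exp(N^{1.8})$. Hence the right-hand side still tends to zero after multiplication by $\exp(2N^{4/5})$ and summation over $m$. Moreover $\|\sP\xi_r\|=O(N)$, so $\hat\chi_r(\sP)^2\xi_r-\xi_r\to0$. We conclude that
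\begin{equation}
\bigl\|1_{[-N,\,-N^{-1/20}]}(\sT/N)\,\xi_r\bigr\|\to0 .
\label{noweight}
\end{equation}

\medskip\noindent\emph{Step 2: the law of large numbers.} For real $\alpha\ne0$, the sequence $\alpha l^{3/2}$ is equidistributed modulo one~\cite[Chapter~1]{KN}. Hence $N^{-1}\sum_{y\in Y_r}\e^{-\ii y\cdot\sP}$ converges strongly to the projection onto the translation invariant vectors. By asymptotic abelianness, for neutral $X\in\fA$ the average $N^{-1}\sum_y\tau_y(X)$ converges strongly to a central operator $Z(X)$. This is also the limit of the ordinary space averages. In the ergodic decomposition it is multiplication by $\nu(X)$.

The distances in $Y_r$ tend to infinity, and $\Delta_H(U)$ is a norm limit of local elements. So the Leibniz rule gives, in norm,
\[
\Delta_H(\cU_r)=\sum_y\tau_y(\Delta_H(U))+o(N),\qquad
\Delta_P(\cU_r)=\sum_y\tau_y(\Delta_P(U)).
\]
Therefore, on $\fD\Omega$,
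\[
N^{-1}\cU_r^*\sH\,\cU_r\to Z(\Delta_H(U)),\qquad
\sP_r=N^{-1}\cU_r^*\sP\,\cU_r\to Z(\Delta_P(U)).
\]
The limits are bounded, so bounded continuous functions of the commuting family $\sP_r$ converge strongly. Writing $|k|=\sum_j(k_j/\jb k)k_j+|k|/\jb k$, we see that $|\sP_r|$ also converges on $\fD\Omega$. Finally, $|\varepsilon(-Nk)/N-c|k||\le\eta|k|+C_\eta/N$ for all $\eta>0$. Thus, on $\fD\Omega$,
\[
\sT_r=N^{-1}\cU_r^*\sT\,\cU_r\to Z=Z(\Delta_H(U))+c\,|Z(\Delta_P(U))| ,
\]
where $\cU_r$ is extended by the identity to the larger space. For nonreal $z$ and $\Phi\in\fD\Omega$ it follows that $(\sT_r-z)^{-1}(Z-z)\Phi\to\Phi$. So the resolvents converge strongly on the GNS space. Hence the spectral measure of $\sT/N$ in $\xi_r$ converges weakly to that of $Z$ in $a_i\Omega$.

By~\eqref{noweight}, the limit gives no mass to $(-\infty,0)$. In other words, for $\pi_\omega$-a.e.\ $\nu$, either $\nu(a_i^*a_i)=0$ or~\eqref{passive} holds for $U$. There are countably many pairs $(U,i)$, and only the vacuum has $\nu(a_i^*a_i)=0$ for all $i$. Every neutral unitary in $\fD$ lies in a finite dimensional subalgebra, so it equals $\e^{\ii A}$ with $A\in\fD$ neutral and self-adjoint. The density of $\fD_0$ completes the proof.
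\end{proof}

The next statement holds for any interaction. It is proved in Section~\ref{sec-p2}.

\begin{prop}\label{prop-work}
Let $\nu\in\cS$ be ergodic and passive, with $n(\nu)>0$. If $\nu'\in\cS$ has the same $n$ and $g$ as $\nu$, and $s(\nu')>s(\nu)$, then $e(\nu')\ge e(\nu)$.
\end{prop}

Our first main result is the Boltzmann hypothesis.

\begin{thm}\label{thm-B}
Let $w=w_0+\kappa w_*$ with $\kappa\ne0$, and let $\omega\in\cS$ be stationary. Then $\pi_\omega$-almost every $\nu$ has one of the following properties:
\begin{enumerate}[(i)]
\item $\nu$ maximizes $s$ among the states of $\cS$ with the same $(n,g,e)$;
\item $\nu$ minimizes $e$ among the states of $\cS$ with the same $(n,g)$.
\end{enumerate}
\end{thm}

\begin{proof}
The vacuum is the only state with $n=0$, so it has both properties. By Proposition~\ref{prop-pass} we may therefore assume that $\nu$ is passive and $n(\nu)>0$. Suppose that (i) is violated by a state $\nu_1$ and (ii) by a state $\nu_2$. For small $t>0$, the state $\nu'=(1-t)\nu_1+t\nu_2$ then contradicts Proposition~\ref{prop-work}.
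\end{proof}

\begin{defn}
A \emph{one-phase region} is an open convex set $\cO\subset\cC$, stable under decrease of $\mu$, such that $\psi\in C^3(\cO)$ and there is a unique equilibrium state $\omega_\lambda$ at each $\lambda\in\cO$. We denote by $\cO_+$ the subset where the Hessian of $\psi$ is positive definite.
\end{defn}

For $\lambda\in\cO$ we write $q(\lambda)=q(\omega_\lambda)=-\nabla\psi(\lambda)$ and $J(\lambda)=J(\omega_\lambda)$. The map $\lambda\mapsto q(\lambda)$ is a local diffeomorphism on $\cO_+$, so alternative (ii) is impossible for densities in $q(\cO_+)$. Alternative (i) then gives $I(\nu,\lambda)=0$. Thus, for the states $\nu$ of Theorem~\ref{thm-B},
\begin{equation}
\lambda\in\cO_+\ \text{ and }\ q(\nu)=q(\lambda)\quad\Longrightarrow\quad\nu=\omega_\lambda .
\label{B}
\end{equation}
This is Assumption {\bf (B)} for our gas.

We next identify the currents. The first step below is Bloch's argument~\cite{Bo}, and the second is an Onsager relation of the type found in~\cite{TV}.

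\begin{prop}\label{prop-cur}
In a one-phase region, $J_{aj}(\lambda)=-\partial_{\lambda_a}(u_j\psi)$. That is, the currents of $n$, $g$ and $e$ are $nu$, $g\otimes u+p\,\mathrm{Id}$ and $(e+p)u$.
\end{prop}

\begin{proof}
We first note that $O(\omega_\lambda)$ is continuous in $\lambda$ for each field $O$. Indeed, $e_0(\omega_{\lambda'})$ is bounded as $\lambda'\to\lambda$. Along a subsequence, let $\omega_{\lambda'}\to\omega$ weak$^*$, and set $D=\lim e_0(\omega_{\lambda'})-e_0(\omega)\ge0$. Semicontinuity gives $I(\omega,\lambda)+c_1D\le0$. Hence $\omega=\omega_\lambda$ and $D=0$, which implies the claim.

Take a constant profile $\lambda\in\cO$. For $\xi\in(2\pi/L)\zz^d$, let $G$ be the second quantization of $\e^{\ii\xi\cdot x}$. Conjugation by $G$ preserves entropy, so the Gibbs variational principle gives
$\tr\rho_L^\lambda(G^*Q_L(\lambda)G-Q_L(\lambda))\ge0$.
We have $G^*PG=P+\xi\cN$. By Taylor's formula and the expression~\eqref{J} of $J_{0j}$,
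\[
G^*H_LG-H_L\le\sum_j\xi_jJ_{0j,L}(1)+C|\xi|^2(\cN+L^d)+o(L^d).
\]
Letting $L\to\infty$, we get $\beta\,\xi\cdot(J_0-nu)+C|\xi|^2\ge0$ for all $\xi\in\rr^d$. Thus $J_0=nu$.

Now take a smooth profile with values in $\cO$. The time evolution also preserves entropy, so
$t\mapsto\tr(\e^{-\ii tH_L}\rho_L^\lambda\e^{\ii tH_L}Q_L(\lambda))$
is minimal at $t=0$. Its derivative vanishes there, and Propositions~\ref{prop-cons} and~\ref{prop-var} yield
\begin{equation}
\int_{\TT^d}\sum_{a,j}\partial_j\lambda_a\,J_{aj}(\lambda(x))\,\dd x=0 .
\label{onsager}
\end{equation}
Applied to profiles depending on $x_j$ only, this says that $\sum_aJ_{aj}\,\dd\lambda_a$ has zero integral on all loops. Hence $J_{aj}=\partial_{\lambda_a}G_j$ for some $G_j\in C^1(\cO)$, and
\begin{equation}
\partial_{\lambda_a}(G_j+u_j\psi)=J_{aj}-u_jq_a+\psi\,\partial_{\lambda_a}u_j .
\label{grad}
\end{equation}
This vanishes for $a=0$. So $G_j+u_j\psi$ and its gradient do not depend on $\lambda_0$.

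Let $\lambda_0\to+\infty$ with the other components fixed. Comparison with the vacuum gives $\psi\ge0$, so that
\[
0\le\psi\le s(\omega_\lambda)-(\lambda_0-C)n-c_1e_0(\omega_\lambda)-\beta\,\omega_\lambda(w).
\]
It follows that $e_0$ is bounded and $n\to0$, so $\omega_\lambda$ tends to the vacuum. Then $s(\omega_\lambda)\to0$ and $\omega_\lambda(w)\to0$, and the same inequality gives $e_0\to0$ and $\psi\to0$. The right-hand side of~\eqref{grad} thus tends to zero. Being independent of $\lambda_0$, it vanishes.
\end{proof}

By Proposition~\ref{prop-cur}, the system~\eqref{euler} reads $\partial_tq(\lambda)+\Div J(\lambda)=0$, or
\begin{equation}
\partial_t\nabla\psi(\lambda)+\sum_j\partial_j\nabla(u_j\psi)(\lambda)=0 .
\label{sym}
\end{equation}
It is symmetric hyperbolic on $\cO_+$. Our second main result is:

\begin{thm}\label{thm-E}
Let $w=w_0+\kappa w_*$ with $\kappa\ne0$, and let $\cO$ be a one-phase region. Let $\lambda\in C^1([0,t_*]\times\TT^d,\cO_+)$ solve the Euler equations, with $\lambda(t)$ a profile for each $t$. Suppose that $S(\rho_L|\rho_L^{\lambda(0)})=o(L^d)$, and set
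\[
\rho_L(t)=\e^{-\ii LtH_L}\rho_L\,\e^{\ii LtH_L}.
\]
Then, for all $t\in[0,t_*]$,
\[
\lim_{L\to\infty}L^{-d}S\bigl(\rho_L(t)\,\big|\,\rho_L^{\lambda(t)}\bigr)=0 ,
\]
and for every field $O$ and every $\varphi\in C^{d+4}(\TT^d)$,
\[
\lim_{L\to\infty}L^{-d}\tr\rho_L(t)O_L(\varphi)=\int_{\TT^d}\varphi(x)\,O(\omega_{\lambda(t,x)})\,\dd x .
\]
\end{thm}

\begin{proof}
Energy and entropy are conserved. By Proposition~\ref{prop-var}, we have $\tr\rho_L(t)H_L^0\le CL^d$ and
\[
L^{-d}S(\rho_L(t))\to\sigma=\int\bigl(\lambda\cdot q(\lambda)+\psi(\lambda)\bigr)(0,x)\,\dd x .
\]
Let $(\omega_{t,x},D_t)$ be a local limit. For $X\in\fD_0$,
\[
\tr\rho_L(t)\tau_{Lx}(\ii[H_L,X])=L^{-1}\partial_t\tr\rho_L(t)\tau_{Lx}(X),
\]
and the right-hand side tends to zero as a distribution. Hence $\omega_{t,x}$ is stationary for a.e.\ $(t,x)$.

Set
\[
\mathcal E(t)=\int I(\omega_{t,x},\lambda(t,x))\,\dd x+\sum_a\int\lambda_a(t)\,\dd D_t^{F_a}.
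\]
By Proposition~\ref{prop-loc}(3), the last term is at least $c_1D_t(\TT^d)$. By Proposition~\ref{prop-cons}, the functions $t\mapsto L^{-d}\tr\rho_L(t)Q_{a,L}(\varphi)$ are uniformly Lipschitz, and the limiting densities and currents satisfy the conservation laws weakly, with initial data $q(\lambda(0))$. Since these limits are measures, we may test the conservation laws with the $C^1$ function $\lambda$. We also use $\partial_t\psi(\lambda)=-\partial_t\lambda\cdot q(\lambda)$, Relation~\eqref{onsager}, and the bound $\int s(\omega_{t,x})\,\dd x\ge\sigma$. This gives, for a.e.\ $t$,
\begin{equation}
\mathcal E(t)\le\int_0^t\Bigl(\int\mathcal R_{t',x}(\omega_{t',x})\,\dd x+CD_{t'}(\TT^d)\Bigr)\dd t',
\label{gron}
\end{equation}
where, with $\lambda=\lambda(t,x)$,
\[
\mathcal R_{t,x}(\nu)=\partial_t\lambda\cdot(q(\nu)-q(\lambda))+\sum_{a,j}\partial_j\lambda_a\,(J_{aj}(\nu)-J_{aj}(\lambda)).
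\]

We claim that $|\mathcal R_{t,x}(\nu)|\le CI(\nu,\lambda)$ for all $\nu\in\cS$ satisfying~\eqref{B}, uniformly in $(t,x)$. Set $\delta=|q(\nu)-q(\lambda)|$. For small $\zeta\in\rr^{d+2}$, the inequality $I(\nu,\lambda+\zeta)\ge0$ gives
\[
I(\nu,\lambda)\ge-\zeta\cdot(q(\nu)-q(\lambda))-C|\zeta|^2 .
\]
Hence $I(\nu,\lambda)\ge C^{-1}\min(\delta,\delta^2)$. If $\delta$ is less than a small constant $\delta_0$, then $q(\nu)=q(\lambda')$ for some $\lambda'\in\cO_+$ with $|\lambda'-\lambda|\le C\delta$. By~\eqref{B}, $\nu=\omega_{\lambda'}$. The Jacobian matrices of $q$ and $J_{\cdot j}$ are symmetric, so
\[
\mathcal R_{t,x}(\nu)=(\lambda'-\lambda)\cdot\bigl(\partial_tq(\lambda)+\Div J(\lambda)\bigr)+O(\delta^2)=O(\delta^2).
\]
If $\delta\ge\delta_0$, then $|\mathcal R_{t,x}(\nu)|\le C(1+\delta)\le C'I(\nu,\lambda)$. This proves the claim.

By Theorem~\ref{thm-B}, the claim applies to almost all ergodic components of $\omega_{t,x}$, and hence by integration to $\omega_{t,x}$. Thus~\eqref{gron} gives $\mathcal E(t)\le C\int_0^t\mathcal E$, and $\mathcal E=0$. So every local limit has $D_t=0$ and $\omega_{t,x}=\omega_{\lambda(t,x)}$ almost everywhere. By the Lipschitz bound, the conserved fields converge at every time $t$. Using Proposition~\ref{prop-var}(1), we get
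\[
L^{-d}S\bigl(\rho_L(t)|\rho_L^{\lambda(t)}\bigr)\to-\sigma+\int\bigl(\lambda\cdot q(\lambda)+\psi(\lambda)\bigr)(t,x)\,\dd x .
\]
The right-hand side vanishes at $t=0$. Its derivative is $\int\lambda\cdot\partial_tq(\lambda)\,\dd x$, which is zero by the Euler equations and~\eqref{onsager}. The last assertion follows from Proposition~\ref{prop-var}(2) applied at time $t$.
\end{proof}

\subsection{One-phase regions at weak coupling}
\label{sec-weak}

As in~\cite{OVY,NY}, Theorem~\ref{thm-E} is restricted to a one-phase region, and we must show that there is one. The terms of~\eqref{wstar} decay less than exponentially in the number of particles involved, so the usual cluster expansions do not apply. The following substitute is proved in Section~\ref{sec-p3}.

\begin{prop}\label{prop-weak}
Let $w$ be an interaction, $\cK\subset\cC$ a compact set, and $k_0\ge3$. There is $\kappa_0>0$ such that, for $|\kappa|\le\kappa_0$, the interaction $\kappa w$ has a one-phase region $\cO$ with $\cK\subset\cO_+$ and $\psi\in C^{k_0}(\cO)$.
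\end{prop}

For $k_0$ large, the system~\eqref{sym} with smooth data has a local solution with the regularity required in Theorem~\ref{thm-E}, by the theory of symmetric hyperbolic systems~\cite{Ka}. This yields a statement which is free of hypotheses on the gas.

\begin{thm}
Let $\cK\subset\cC$ be compact. There is $\kappa_0>0$ such that the following holds for the interaction $\kappa(w_0+w_*)$ and every fixed $\kappa$ with $0<|\kappa|\le\kappa_0$. Each smooth profile with values in the interior of $\cK$ is the initial datum of a solution of~\eqref{euler} on some interval $[0,t_*]$ with $t_*>0$. The conclusions of Theorem~\ref{thm-E} hold for this solution as long as it keeps the regularity stated there and stays in $\cK$.
\end{thm}

\section{Proofs of Propositions~\ref{prop-cons}--\ref{prop-var}, \ref{prop-work} and~\ref{prop-weak}}
\label{sec-proofs}

\subsection{Proof of Propositions~\ref{prop-cons}--\ref{prop-var}}
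\label{sec-p1}

We begin with some one-particle estimates. If $\varphi=\e^{2\pi\ii l\cdot x}$, then $\varphi_L$ shifts momenta by $\xi=2\pi l/L$, and $h(k+\xi)\le C\jb\xi h(k)$. Taylor's formula in $\xi$ and summation of Fourier series give the following form estimates for $\varphi\in C^{d+4}$:
\begin{gather}
\{\varphi_L,F\}=O(1)h,\qquad
\varphi_LF\varphi_L-\tfrac12\{\varphi_L^2,F\}=O(L^{-1})h,\label{c1}\\
\ii L\bigl[h,\{\varphi_L,F\}\bigr]-\sum_j\{(\partial_j\varphi)_L,F\partial_j\varepsilon\}=O(L^{-1})h .\label{c2}
\end{gather}
Applying~\eqref{c1} to $\sqrt{\varphi+\eta}$ with $\eta$ small, we get
\begin{equation}
\{\varphi_L,F\}\ge-o(1)h\qquad\text{if }\varphi\ge0\text{ and }F\ge0 .
\label{garding}
\end{equation}
Applying~\eqref{garding} to $\|\varphi\|_\infty\pm\varphi$ and $Ch\pm F$ gives $\pm\{\varphi_L,F\}\le(C\|\varphi\|_\infty+o(1))h$. Given a profile $\lambda$, we freeze it on a fine partition of unity and obtain $\sum_a\frac12\{\lambda_{a,L},F_a\}\ge\frac32c_1h-C$ for large $L$. By the Pauli principle,
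\begin{equation}
c_1H_L^0-CL^d\le Q_L(\lambda)\le C(H_L^0+L^d).
\label{coercive}
\end{equation}
Thus $Q_L(\lambda)$ defines a closed form, and $\e^{-Q_L(\lambda)}$ is of trace class.

\medskip\noindent{\bf Conservation laws.} Let $\Pi$ be the projection onto the span of $\cF_r$, and let $T$ be a symmetric one-particle operator. Then
\[
[w_r,\dG(T)]=[w_r,\dG(T\Pi+\Pi T-\Pi T\Pi)],\qquad
\|[w_r,\dG(T)]\|\le6\|w_r\|\sum_{f\in\cF_r}\|Tf\| .
\]
Denote the position operator by $y$, and take $T=\frac L2\{\varphi_L(x+y)-\varphi_L(x),F_a\}$. For $f\in\cF_r$, the norm $\|Tf\|$ is bounded by a fixed power of $R_r$. As $L\to\infty$, $Tf$ approaches $\frac12\nabla\varphi(x/L)\cdot\{y,F_a\}f$ in $L^2$, uniformly in $x$. By dominated convergence in $r$, this determines the commutator of $\tau_x(w^L)$ with $\dG(\frac12\{\varphi_L-\varphi_L(x),F_a\})$ up to $o(L^{-1})$.

The remaining term $\int\varphi_L(x)\,\ii[\tau_x(w^L),\dG(F_a)]\,\dd x$ vanishes for $a=0$. For $1\le a\le d$ it equals $\int\varphi_L\,\partial_a\tau_x(w^L)\,\dd x$, and we integrate by parts. For $a=d+1$ it cancels against $\ii[H_L^0,\int\varphi_L\tau_x(w^L)\,\dd x]$. In this last case there is also the term
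\[
\tfrac12\iint(\varphi_L(x')-\varphi_L(x))\,\ii[\tau_x(w^L),\tau_{x'}(w^L)]\,\dd x\,\dd x' ,
\]
in which we expand $\varphi$. Together with~\eqref{c2}, this proves Proposition~\ref{prop-cons}, with
\begin{equation}
J_{aj}=\Bigl(F_a\partial_j\varepsilon,\ \ \ii[w,\dG(\tfrac12\{y_j,F_a\})]-\delta_{aj}w
+\tfrac12\delta_{a,d+1}\int x_j\,\ii[w,\tau_x(w)]\,\dd x\Bigr).
\label{J}
\end{equation}
These fields vanish in the vacuum because $w$ annihilates it.

\medskip\noindent{\bf Local limits.} Part~(1) of Proposition~\ref{prop-loc} follows from weak$^*$ compactness and the separability of $\fA$. The limit states are translation invariant, because a fixed translation shifts the variable $x$ by $O(1/L)$.

Let $0\le\vartheta\le1$ be a smooth cutoff function of $(k,m)$ with bounded support, and let $\vartheta'$ be another one, equal to $1$ on the support of $\vartheta$. The operator $F\vartheta\varphi_L$ differs from $F\vartheta\varphi_L\vartheta'$ by $O(L^{d-1})$ in trace norm. Moreover $\dG(F\vartheta\varphi_L\vartheta')=\int\varphi_L(x)\tau_x(X)\,\dd x$, where $X$ is a finite sum of terms $a^*(f)a(f')$ with periodized Schwartz functions. So for the truncated symbol $F\vartheta$, Part~(2) follows from Part~(1), with no defect. The same is true for the term containing $v$.

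For a general symbol $F$, the expectations converge along a subsequence to a distribution in $(t,x)$, by~\eqref{c1}. If $F(1-\vartheta)\ge0$, then by~\eqref{garding} this distribution dominates the one associated with $F\vartheta$. Let $\vartheta\uparrow1$. For $F=h$, monotone convergence shows that $\omega_{t,x}\in\cS$ and that the defect is a positive measure. For the other symbols we use dominated convergence and compare with $Ch\pm F$. The energy bound holds at each time, so the defects disintegrate as $\dd t\,D_t^F$. This gives Parts~(2) and~(3).

For Part~(4), tile $(\zz/L\zz)^d$ by translates of a cube $\Lambda$, leaving $O(L^{d-1})$ sites. Apply subadditivity of the entropy to the blocks $\Lambda\times B$ and to the remaining single modes. Do this for all translates of $\rho_L(t)$, which have the same entropy, and average. As in~\eqref{tail}, we find
\[
L^{-d}S_L\le\frac1{|\Lambda|}\int S\bigl(\rho_L(t)\circ\tau_{Lx}|_{\Lambda\times B}\bigr)\,\dd x
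+C\eta+\sum_{\iota\notin B}\e^{-\eta E_\iota}+o(1).
\]
The entropy of a finite system is continuous and concave. Its integral over $x$ and over any set of times is therefore weak$^*$ upper semicontinuous. We conclude by letting $L\to\infty$, then $\Lambda$ and $B$ increase, and finally $\eta\to0$.

\medskip\noindent{\bf The variational principle.} For $\omega\in\cS$, let $\omega^B$ be the product of $\omega|_{\zz^d\times B}$ and the vacuum on the other modes. This state is $\zz^d$-invariant. Its mean density for a field $O=(F,v)$ is
\begin{equation}
O(\omega^B)=\sum_{\iota,\iota'\in B}\sum_z\langle\phi_{0\iota},F\phi_{z\iota'}\rangle\,\omega(a_{0\iota}^*a_{z\iota'})
+\int_{[0,1]^d}\omega^B(\tau_y(v))\,\dd y .
\label{trunc}
\end{equation}
By~\eqref{matrix} and~\eqref{weights}, the series over all $\iota,\iota'$ converges absolutely. Also $\omega^B\to\omega$ weak$^*$. Hence $O(\omega^B)\to O(\omega)$ as $B$ increases.

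Divide $\TT^d$ into small cubes. In each of them choose $\omega$ nearly maximizing $s-\lambda\cdot q$ at the center. These states have uniformly bounded $e_0$. Restrict each $\omega^B$ to the sites $z$ in the corresponding dilated cube, and use the product of these restrictions in the finite volume Gibbs variational principle. Letting $L\to\infty$, then increasing $B$ and refining the cubes, we get
\begin{equation}
\liminf L^{-d}\log Z_L(\lambda)\ge\int\psi(\lambda(x))\,\dd x .
\label{lower}
\end{equation}

Now let $S(\rho_L|\rho_L^\lambda)=o(L^d)$; for instance, $\rho_L=\rho_L^\lambda$. Then $\rho_L$ has finite energy, and
\[
0\le\log Z_L(\lambda)=S(\rho_L)-\tr\rho_LQ_L(\lambda)+o(L^d),
\]
where the first inequality comes from the vacuum. Since $S(\rho)\le\eta\tr\rho H_L^0+C_\eta L^d$, the bound~\eqref{coercive} gives $\tr\rho_LH_L^0=O(L^d)$. Along the subsequence defining any local limit, Proposition~\ref{prop-loc} yields
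\[
\limsup L^{-d}\log Z_L(\lambda)\le\int\psi(\lambda(x))\,\dd x-\int I(\omega_x,\lambda(x))\,\dd x-c_1D(\TT^d).
\]
By~\eqref{lower}, the last two terms vanish, and there is no loss in the entropy inequality. This proves Proposition~\ref{prop-var}.

\subsection{Proof of Proposition~\ref{prop-work}}
\label{sec-p2}

We need a number conserving version of the usual extraction of work from many copies of a state; compare~\cite{AF}.

\begin{lem}\label{lem-types}
Let $\sigma,\sigma'$ be density matrices on finitely many modes, commuting with $\cN$ and having the same mean particle number. Suppose that $\sigma'$ is faithful and $S(\sigma')>S(\sigma)$. Then there are neutral unitaries $W_K$ on $K$ copies of these modes such that the average of the $K$ marginals of $W_K\sigma^{\otimes K}W_K^*$ tends to $\sigma'$ as $K\to\infty$.
\end{lem}

\begin{proof}
Choose eigenbases of $\sigma$ and of $\sigma'$ consisting of eigenvectors of $\cN$. Call a word of length $K$ in the first basis typical if its frequencies are within $K^{-1/3}$ of the eigenvalues of $\sigma$. There are $\e^{KS(\sigma)+o(K)}$ typical words, and their total probability tends to one. Their particle numbers are within $O(K^{2/3})$ of the mean.

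For each such particle number, we can choose frequencies in the second basis, within $O(K^{-1/3})$ of the eigenvalues of $\sigma'$, which give exactly this number. It suffices to round the eigenvalues and then to trade the vacuum vector against a one-particle vector, which is possible because $\sigma'$ is faithful. There are $\e^{KS(\sigma')+o(K)}$ words with these frequencies. So for large $K$ we can map the typical words injectively to such words. We extend this map to a bijection of the two product bases in each sector of the particle number.
\end{proof}

Let $\Xi=\Lambda\times B$, with $\Lambda$ a cube, and let $\sigma=\nu|_\Xi$. We write $\mathrm{err}$ for any quantity such that $\mathrm{err}/|\Lambda|\to0$ when first $\Lambda$ and then $B$ increase.

The mean numbers of particles per site in the modes $B$, for $\nu$ and for $\nu'$, both tend to $n(\nu)>0$. We make them equal by mixing $\nu'|_\Xi$, with a weight tending to zero as $B$ increases, with one of two fixed states. These are the vacuum and the state in which a fixed set of more than $n(\nu)$ modes is filled at each site. We then mix in an arbitrarily small multiple of a faithful neutral state with the same mean number. Call the result $\sigma'$. By concavity, $S(\sigma')>S(\sigma)$ if $B$ and then $\Lambda$ are large. Let $W_K$ be given by Lemma~\ref{lem-types}.

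For $Q=H$ or $P_j$, there is $Q^\Xi\in\fA$ with $[Q,X]=[Q^\Xi,X]$ for all $X\in\fA_\Xi$. It consists of the one-body terms $\langle\phi_i,F\phi_{i'}\rangle a_i^*a_{i'}$ with $i$ or $i'$ in $\Xi$ and, for $Q=H$, of the terms $\tau_x(w_r)$ whose spatial support meets that of $\Xi$.

Given widely separated points $x_1,\dots,x_K$, let $W\in\fD$ be the following neutral unitary in the algebra generated by the $\tau_{x_l}(\fA_\Xi)$: apply a gauge rotation of angle $\vartheta_l$ to the $l$-th copy, for each $l$, and then apply $W_K$. As the separations tend to infinity,
\[
\Delta_Q(W)-\sum_l\bigl(W^*\tau_{x_l}(Q^\Xi)W-\tau_{x_l}(Q^\Xi)\bigr)\to0 .
\]
Consider the state
\[
X\mapsto\frac1K\sum_l\nu\bigl(W^*\tau_{x_l}(X)W\bigr).
\]
Average it over the angles, and over the points $x_l\in[0,R]^d$ with mutual distances at least $\sqrt R$. Let $\tilde\nu$ be a weak$^*$ limit point as $R\to\infty$ and then $K\to\infty$. It has three properties.

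First, $\tilde\nu=\sigma'$ on the neutral elements of $\fA_\Xi$. Indeed, the average over the angles leaves only products of neutral elements of the $K$ copies. By ergodicity, the average of $\nu$ on such products tends to $\sigma^{\otimes K}$.

Second, $\tilde\nu(a_i^*a_i)=\nu(a_i^*a_i)$ for $i\notin\Xi$, because $\tau_{x_l}(a_i^*a_i)$ commutes with $W$ for large $R$.

Third,
\begin{equation}
(\tilde\nu-\nu)(H^\Xi)+c\,|(\tilde\nu-\nu)(P^\Xi)|\ge0 .
\label{avg}
\end{equation}
To see this, note that $\nu(\Delta_Q(U\tau_y(U')))\to\nu(\Delta_Q(U))+\nu(\Delta_Q(U'))$ as $y\to\infty$. So the inequality~\eqref{passive} holds for finite sums of the vectors $(\nu(\Delta_H(U)),\nu(\Delta_P(U)))$. Being homogeneous, it holds on their closed convex hull.

It remains to evaluate~\eqref{avg}. By~\eqref{matrix} and the Cauchy--Schwarz inequality, the one-body terms with $i\in\Xi$ and $i'\notin\Xi$ contribute at most
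\[
C_p\sum_{i\in\Xi,\ i'\notin\Xi}\jb{i-i'}^{-p}(E_\iota n_i)^{1/2}(E_{\iota'}n_{i'})^{1/2},
\]
where $n_i$ is the occupation of the mode $i$ in $\nu$ or in $\tilde\nu$. By~\eqref{weights}, the part with $\iota'\notin B$ is at most $C|\Lambda|(\sum_{\iota\notin B}E_\iota\nu(a_{0\iota}^*a_{0\iota}))^{1/2}$. The rest has $z'\notin\Lambda$ and is $o(|\Lambda|)$. So these terms are $\mathrm{err}$. The one-body terms inside $\Xi$ are evaluated as in~\eqref{trunc}.

The interaction part of $H^\Xi$ is $\sum_{z\in\Lambda}\tau_z(\bar w)+o(|\Lambda|)$ in norm, with $\bar w=\int_{[0,1]^d}\tau_y(w)\,\dd y$. The element $\bar w$ is a norm limit of neutral elements involving finitely many modes. Altogether,
\[
(\tilde\nu-\nu)(H^\Xi)=|\Lambda|(e(\nu')-e(\nu))+\mathrm{err},\qquad
(\tilde\nu-\nu)(P^\Xi)=\mathrm{err}.
\]
Now~\eqref{avg} gives $e(\nu')\ge e(\nu)$.

\subsection{Proof of Proposition~\ref{prop-weak}}
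\label{sec-p3}

We represent the Gibbs state as the invariant state of an auxiliary Markov semigroup. We use the detailed balance generator of~\cite{CKG}, in the form given in~\cite{DLL}, and the oscillator norm method of~\cite{MZ,RFA}. For weakly interacting lattice fermions this method is developed in~\cite{SMBB}. Here the one-body operator is unbounded and there are infinitely many modes per site, so we give the full argument.

Let $\mathcal V$ be an open convex set of $(\lambda_1,\dots,\lambda_{d+1})$, with compact closure, such that $\cK\subset\cO=\rr\times\mathcal V$ and $\overline\cO\subset\cC$. Fix a neutral self-adjoint $X_0\in\fD$ and a small real parameter $\zeta$. On the torus, set
\[
\fk=\sum_{a\ge1}\lambda_aF_a,\qquad
v=\int_{[0,1]^d}\tau_y(\beta\kappa w^L+\zeta X_0)\,\dd y,\qquad V=\sum_z\tau_z(v),
\]
and $K_0=\dG(\fk)$, $K=K_0+V$. Let $\omega$ be the state with density matrix $\rho\propto\e^{-K-\lambda_0\cN}$. Let $\alpha_t$ and $\alpha_t^0$ be the Heisenberg dynamics of $K$ and $K_0$.

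All constants below are independent of $L$ and of $\lambda\in\cO$. The letter $p'$ denotes an exponent which depends only on $p$, $d$ and $k_0$, and may change from line to line. Only finitely many exponents are used in the proof.

\medskip\noindent{\bf Norms.} For even or odd $X$, let $\partial_lX$ stand for the graded commutators $[a_l,X\}$ and $[a_l^*,X\}$, and let $\|\partial_lX\|$ be the sum of their norms. Set
\[
[X]_{i,p}=\sum_l\jb{l-i}^p\|\partial_lX\|,\qquad|X|_{i,p}=\|X\|+[X]_{i,p}.
\]
The norm $|\cdot|_{i,p}$ is submultiplicative. Fix a mode $o$ at $z=0$. By the definition of an interaction, $|v|_{o,p}\le C_p|\kappa|+C_{p,X_0}|\zeta|$. Let $\eta$ be the largest of the norms $|v|_{o,p}$ that occur. We assume $\eta$ small.

Let $\mathbb E_\Xi$ be the trace preserving conditional expectation onto $\fA_\Xi$. Removing one mode at a time gives $\|X-\mathbb E_\Xi X\|\le\sum_{l\notin\Xi}\|\partial_lX\|$. This has two consequences. First,
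\[
\|[Y,X\}\|\le2\|Y\|\sum_{l\in\Xi}\|\partial_lX\|\qquad\text{for }Y\in\fA_\Xi .
\]
Second, $X=\sum_{R\ge0}X_R$, where $X_R$ is supported in the ball of radius $R$ around $i$ and $\|X_R\|\le C\jb R^{-p}|X|_{i,p}$. Such a ball contains $O(\jb R^{2d+2})$ modes. Decomposing both $X$ and $Y$ in this way, we get
\begin{equation}
|[Y,X\}|_{i,p}\le C\jb{i-i'}^{-p}\,|Y|_{i',p'}|X|_{i,p'} .
\label{comm}
\end{equation}

Call $X\mapsto Y_1[Y_2,X\}Y_3$ an \emph{elementary map at $i$}, of size $\prod_j|Y_j|_{i,p'}$. Let $\cG=\sum_i\cG_i$, where $\cG_i$ is a sum of parity preserving elementary maps at $i$, of total size $O(\eta)$. The decomposition above gives $\cG_i=\sum_R\cG_{i,R}$, with $\cG_{i,R}$ supported in the ball of radius $R$ around $i$. The commutator $[\partial_l,\cG_{i,R}]$ vanishes unless $l$ is in this ball. In that case its value on $X$ is bounded by $C\eta\jb R^{-p'}$ times the sum of the $\|\partial_{l'}X\|$ over the ball. Summing over $i$ and $R$,
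\begin{equation}
\|[\partial_l,\cG]X\|\le C\eta\sum_{l'}\jb{l-l'}^{-p}\|\partial_{l'}X\| .
\label{dob}
\end{equation}

\medskip\noindent{\bf Functions of $\ad K$.} We have
\[
u_{ll'}(t)=|\langle\phi_{l'},\e^{-\ii t\fk}\phi_l\rangle|\le C\jb t^{p'}\jb{l-l'}^{-p}.
\]
This follows from~\eqref{matrix} and from the boundedness of the iterated commutators of $h_{\rm int}$ with $j$. Duhamel's formula for $\alpha_{-t}(a_l)$ gives, for $t\ge0$,
\[
\|\partial_l\alpha_t(X)\|\le\sum_{l'}u_{ll'}(t)\|\partial_{l'}X\|
+\int_0^t\sum_{l'}u_{ll'}(t-t')\,\|[\partial_{l'},\ad V]\alpha_{t'}(X)\|\,\dd t' .
\]
We insert~\eqref{dob}, bound $\jb t^{p'}$ by $C\e^{|t|/2}$, and iterate. Negative times are treated in the same way. For small $\eta$ we obtain
\begin{equation}
|\alpha_t(X)|_{i,p}\le C\e^{|t|}|X|_{i,p}.
\label{LR}
\end{equation}

Let $f(x)=(1+\e^x)^{-1/2}$, and let $G$ be one of the functions $f(\cdot\pm\lambda_0)$ and $\tanh(\cdot/4)$. By analyticity in a strip, $G'(x)=\int\gamma(t)\e^{\ii tx}\dd t$ with $|\gamma(t)|\le C\e^{-2|t|}$, uniformly in $\lambda_0$. Taking matrix elements between eigenvectors, one checks that
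\begin{align*}
G(\ad K)X&=G(0)X+\int\!\!\int_0^1\gamma(t)\,\alpha_{\theta t}([K,X])\,\dd\theta\,\dd t,\\
G(\ad K)X-G(\ad K_0)X&=\int\!\!\int_0^1\gamma(t)\,\alpha_{\theta t}\bigl([V,\alpha^0_{(1-\theta)t}(X)]\bigr)\,\dd\theta\,\dd t .
\end{align*}
By~\eqref{matrix}, $K$ is a sum of terms centered at the modes $i=(z,\iota)$, with norms $O(\jb\iota)$. The terms of $V$ are centered at the translates of $o$. So~\eqref{comm} and~\eqref{LR} give
\begin{equation}
\begin{split}
|G(\ad K)X|_{i,p}&\le C\jb\iota\,|X|_{i,p'},\\
|G(\ad K)X-G(\ad K_0)X|_{i,p}&\le C\eta\jb\iota^{-p}|X|_{i,p'} .
\end{split}
\label{filter}
\end{equation}
We can differentiate the first formula with respect to $(\lambda,\zeta)$, using
\[
\partial\alpha_t(X)=\ii\int_0^t\alpha_{t-t'}([\partial K,\alpha_{t'}(X)])\,\dd t' .
\]
Derivatives in $\lambda_0$ only produce powers of $t$. Hence the first bound in~\eqref{filter} also holds for the derivatives of order at most $k_0+1$, with $\jb\iota$ replaced by $\jb\iota^{k_0+2}$.

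\medskip\noindent{\bf The semigroup.} Define
\[
A_i^+=f(\ad K+\lambda_0)a_i^*,\qquad A_i^-=f(\ad K-\lambda_0)a_i,\qquad
B_i=\sum_\pm A_i^{\pm*}A_i^\pm ,
\]
and, for even $X$,
\[
\cL_iX=\sum_\pm A_i^{\pm*}XA_i^\pm-\tfrac12\{B_i,X\}+\ii[T_i,X],\qquad
T_i=\tfrac\ii2\tanh(\tfrac14\ad K)B_i .
\]
Since $f(-x)=\e^{x/2}f(x)$, we have $A_i^\pm\rho^{1/2}=\rho^{1/2}A_i^{\mp*}$. So the predual of $\cL_i$ maps $\rho$ to
\[
\rho^{1/2}B_i\rho^{1/2}-\tfrac12\{B_i,\rho\}-\ii[T_i,\rho],
\]
which vanishes in an eigenbasis of $\rho$ and $\cN$. Thus $\omega\circ\cL_i=0$. To let $\cL_i$ act on odd elements, we multiply them by one auxiliary Majorana operator.

Set $\cL=\sum_i\cL_i$. By~\eqref{comm}, this series converges on elements with $[X]_{o,p'}<\infty$. Let $\cL^0$ be the same sum for $V=0$. The one-particle operators corresponding to the $B_i$ then sum to a function of $\fk$, so the terms $T_i$ sum to zero. In an eigenbasis of $\fk$, the generator $\cL^0$ acts on each mode separately. It fills the mode at rate $f(\fk+\lambda_0)^2$ and empties it at rate $f(-\fk-\lambda_0)^2$. These rates add up to one. Hence $\cL^0$ generates a contraction semigroup, and
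\[
\partial_l\,\e^{t\cL^0}=\e^{-t/2}\,\e^{t\cL^0}\partial_l .
\]

We have $A^*XA-\frac12\{A^*A,X\}=\frac12A^*[X,A]+\frac12[A^*,X]A$. So by~\eqref{filter}, $\cL_i-\cL_i^0$ is a sum of elementary maps at $i$, of total size $O(\eta\jb\iota^{-p})$. In particular, $\cG=\cL-\cL^0$ satisfies~\eqref{dob}, and it is a bounded operator for each $L$. The polynomials in the eigenmodes of $\fk$ form a core for $\cL$. On this core $\cL$ is a limit of bounded Lindblad generators, hence dissipative. So $\e^{t\cL}$ is a contraction on even and on odd elements, and it preserves $\omega$. Duhamel's formula gives
\[
\|\partial_l\e^{t\cL}X\|\le\e^{-t/2}\|\partial_lX\|
+\int_0^t\e^{-(t-t')/2}\|[\partial_l,\cG]\e^{t'\cL}X\|\,\dd t' .
\]
For small $\eta$, iteration with~\eqref{dob} yields $[\e^{t\cL}X]_{o,p}\le\e^{-t/4}[X]_{o,p}$. Since $\|Y-\omega(Y)\|\le2[Y]_{o,0}$, the integral
\[
\hat X=\int_0^\infty\bigl(\e^{t\cL}X-\omega(X)\bigr)\dd t
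\]
converges for even $X$ with $[X]_{o,p}<\infty$. It satisfies $[\hat X]_{o,p}\le4[X]_{o,p}$ and $\cL\hat X=\omega(X)-X$. Approximating $\hat X$ by $\mathbb E_\Xi\hat X$ shows that, for large $p$, $\cL\hat X$ is given by the series $\sum_i\cL_i\hat X$.

\medskip\noindent{\bf Conclusion.} For each $L$, the state $\omega$ is smooth in $(\lambda,\zeta)$. Differentiate the identity $\omega(\cL Y)=0$ with $Y$ fixed, and then put $Y=\hat X$. For a multi-index $\alpha\ne0$ we get
\[
(\partial^\alpha\omega)(X)=\sum_{\alpha'<\alpha}\binom\alpha{\alpha'}
(\partial^{\alpha'}\omega)\bigl((\partial^{\alpha-\alpha'}\cL)\hat X\bigr).
\]
The derivatives of $\cL_i$ are sums of elementary maps at $i$ whose size grows polynomially in $\iota$. By~\eqref{comm}, $|(\partial^\alpha\cL)Y|_{o,p}\le C[Y]_{o,p'}$. By induction,
\[
|(\partial^\alpha\omega)(X)|\le C|X|_{o,p'}\qquad\text{for }|\alpha|\le k_0+1 .
\]

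Let $\psi_L(\lambda,\zeta)=L^{-d}\log\tr\e^{-K-\lambda_0\cN}$, and let $\psi_L^0$ be its value for $V=0$. Then
\[
\psi_L-\psi_L^0=-\int_0^1\omega^{(\theta)}(v)\,\dd\theta ,
\]
where $\omega^{(\theta)}$ is the Gibbs state with $V$ replaced by $\theta V$. This difference is therefore bounded in $C^{k_0+1}$, uniformly in $L$. At $\zeta=0$ its $C^{k_0+1}$ norm in $\lambda$ is $O(\kappa)$. By Proposition~\ref{prop-var}(1), $\psi\in C^{k_0}(\cO)$, and $\psi$ differs by $O(\kappa)$ in $C^{k_0}$ from
\[
\psi^0(\lambda)=(2\pi)^{-d}\int\tr\log\bigl(1+\e^{-\sum_a\lambda_aF_a(k)}\bigr)\dd k .
\]
The Hessian of $\psi^0$ is positive definite, since the $F_a$ are linearly independent. For small $\kappa$, so is that of $\psi$ on $\cK$.

Finally, fix $\lambda\in\cO$. Along a subsequence, $\psi_L(\lambda,\zeta)$ converges near $\zeta=0$ to a $C^1$ function $\psi_\infty(\zeta)$ with $\psi_\infty(0)=\psi(\lambda)$. Let $\nu$ be an equilibrium state at $\lambda$; there is one by Proposition~\ref{prop-var}(2). The trial states used for~\eqref{lower} give
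\[
\psi_\infty(\zeta)\ge\psi(\lambda)-\zeta\,\nu(X_0).
\]
Hence $\nu(X_0)=-\psi_\infty'(0)$ does not depend on $\nu$. Since $X_0$ is arbitrary and $\kappa_0$ does not depend on it, the equilibrium state is unique.

\appendix
\section{Glossary of terms}
\label{app}

\begin{itemize}\itemsep0pt
\item $h=\varepsilon(k)+h_{\rm int}$: the one-particle Hamiltonian; $c$: the limiting speed.
\item $\fA$, $\fD$: the CAR algebra and its subalgebra of smooth local polynomials.
\item $w$: an interaction; $w_*$: the interaction~\eqref{wstar}.
\item $\phi_i$, $i=(z,\iota)$: the local cosine basis; $a_i=a(\phi_i)$.
\item $\cS$: the translation and gauge invariant states with finite one-body energy density $e_0$.
\item $s(\omega)$: the specific entropy; $\pi_\omega$: the ergodic decomposition of $\omega$.
\item $Q_a$, $J_{aj}$: the conserved fields and their currents; $q=(n,g,e)$.
\item $\cC$: the cone of parameters $\lambda=\beta(-\mu,-u,1)$; $\psi=\beta p$.
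\item $I(\omega,\lambda)$: the free energy excess; $\omega_\lambda$: the equilibrium state; $\rho_L^\lambda$: the local Gibbs state.
\item $\cO$: a one-phase region; $\cO_+$: the part where the Hessian of $\psi$ is positive definite.
\end{itemize}

\end{document}
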